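# Edit Distance in Almost-Quadratic Time and Square-Root Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the exact computation of the edit distance with read-only input and small working memory. For strings of length $n$, the classical algorithms take $O(n^2)$ time and $O(n)$ space, and the best published polynomial-time algorithm still needs $n^{1-o(1)}$ space. We show that the space can be reduced to about its square root with almost no loss in time. For every fixed $\varepsilon>0$, we give two deterministic algorithms:

1. The first finds the edit distance and an optimal alignment in $O(n^{2+\varepsilon})$ time and $\sqrt n\,\mathrm{polylog}\,n$ space. It also handles weighted edit distance, longest common subsequence, dynamic time warping, and the distances from all prefixes of a string to the language of palindromes.
2. The second computes distances up to a threshold $k$ in $O(n^{1+\varepsilon}k)$ time and $\sqrt k\,\mathrm{polylog}\,n$ space. Consequently, the low-distance problems for palindromes and squares can be solved in space polynomially smaller than $k$.

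Both follow from an algorithm that finds shortest walks through a chain of Monge matrices in almost-linear time, without storing a full layer of the dynamic programming table.

## 1 Introduction

The *edit distance* $\mathsf{ed}(X,Y)$ is the least number of insertions, deletions, and substitutions that turn $X$ into $Y$. The standard dynamic programme [22] computes it in $O(n^2)$ time, and Hirschberg [11] showed in 1975 that $O(n)$ space suffices even to recover an optimal alignment. If only distances up to $k$ matter, $O(nk)$ time and $O(k)$ space suffice [21]. Under the Strong Exponential Time Hypothesis (SETH), quadratic time is optimal up to a factor $n^{o(1)}$ [4]. The space bounds are simply the length of one row of the table.

Bathie, Kociumaka, and Starikovskaya [5] asked how little memory is needed to measure the distance from a string to the language PAL of palindromes or the language SQ of squares. Their read-only algorithms use $k^4\,\mathrm{polylog}\,n$ space. Both problems reduce to edit distance computations, so going below $k$ means computing the edit distance with less memory than one row. In this work, we show how to do so at almost the cost of filling the table once.

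**Our results.** We consider the following problems.

**Problem 1.1 (Grid-SP).**
*Input:* The directed graph on $[0..m]\times[0..m']$, where $m,m'\le n$, with edges from $(i,j)$ to $(i+1,j)$, $(i,j+1)$, and $(i+1,j+1)$. Each edge has an integer weight in $[0..U]$, for $U=n^{O(1)}$, computable in constant time.
*Output:* The distances from $(0,0)$ to $(m,0),\dots,(m,m')$, and a shortest path to $(m,m')$.

**Problem 1.2 ($k$-ED).**
*Input:* Strings $X,Y$ of length at most $n$, and an integer $k\in[1..n]$.
*Output:* The value $\min\{k+1,\mathsf{ed}(X,Y)\}$ and, if it is at most $k$, an optimal alignment.

Below, $\varepsilon>0$ is any constant, and $\tilde O(\cdot)$ hides a power of $\log n$ whose exponent may depend on $\varepsilon$.

**Theorem 1.3.** *There is a deterministic read-only algorithm that solves Grid-SP in $O(n^{2+\varepsilon})$ time and $\tilde O(\sqrt n)$ space. Alternatively, it can be run in $n^{2+o(1)}$ time and $n^{1/2+o(1)}$ space.*

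**Theorem 1.4.** *There is a deterministic read-only algorithm that solves $k$-ED in $O(n^{1+\varepsilon}k)$ time and $\tilde O(\sqrt k)$ space.*

Thus the edit distance can be computed in SETH-optimal time, up to a factor $n^{o(1)}$, and in $n^{1/2+o(1)}$ space simultaneously. Table 1 lists further consequences.

| Problem | Time | Space | Reference |
|---|---|---|---|
| Edit distance, LCS | $O(n^2)$ | $O(n)$ | [11, 22] |
| Edit distance, LCS | $O(n^3)$ | $n/2^{\Theta(\sqrt{\log n})}$ | [13] |
| Weighted edit distance, LCS, DTW, discrete Fréchet | $O(n^{2+\varepsilon})$ | $\tilde O(\sqrt n)$ | Cor. 5.2 |
| Matching a length-$m$ pattern with edits | $O(nm^{1+\varepsilon})$ | $\tilde O(\sqrt m)$ | Cor. 5.3 |
| Distances from all prefixes to PAL | $O(n^{2+\varepsilon})$ | $\tilde O(\sqrt n)$ | Cor. 5.4 |
| $k$-ED (value only) | $O(nk)$ | $O(k)$ | [21] |
| $k$-ED; distance to PAL up to $k$ | $O(n^{1+\varepsilon}k)$ | $\tilde O(\sqrt k)$ | Thm 1.4, Cor. 5.5 |
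| Distance to SQ up to $k$ | $O(n^{1+\varepsilon}k^2)$ | $\tilde O(\sqrt k)$ | Cor. 5.5 |

*Table 1: Previous and new bounds. All times are total times.*

We do not prove that $\sqrt n$ is optimal for almost-quadratic time. Also, running Corollary 5.5 after every character gives online algorithms with much less space than those of [5], but their time per character is not polynomial in $k$ and $\log n$.

**Techniques.** The region between two shortest paths from a common source contains a shortest path to every target between them. It can therefore be processed on its own, and its rows are short if it is thin. Moreover, a path can be stored to within $\pm\sqrt n$ using $O(\sqrt n)$ words. The difficulty is to find the paths that cut the table into thin regions, since they depend on values we cannot store.

We divide a region into $t$ bands of small area and advance one band at a time. Throughout, we keep the part already visited divided into thin *tubes*, each covering about a $1/s$ fraction of the area, where $s\gg t$. The tubes are recomputed about $t$ times, but they are $s$ times smaller than the region. The bands are only $t$ times smaller, but two nested binary searches ensure that they are recomputed only polylogarithmically many times. Balancing $s$ and $t$ makes the total time almost linear in the area.

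### 1.1 Related work

**Exact algorithms in sublinear space.** Savitch's theorem [18] gives $O(\log^2n)$ bits and quasi-polynomial time. The closest earlier result is that of Kiyomi, Horiyama, and Otachi [13], who achieve $O(n^3)$ time and $O(n\log^{1.5}n/2^{\sqrt{\log n}})$ bits. Chmel et al. [8] obtained a catalytic counterpart. Polynomial time with $O(n^{1-\delta})$ space is stated as an open problem in [7, 13, 16]. Approximation algorithms with much smaller space are known [7].

**Sketches.** Edit distance sketches of size $k\cdot n^{o(1)}$ exist [14], and $\Omega(k)$ bits are necessary [12]. Theorem 1.4 shows that this lower bound does not extend to working memory when the input can be reread.

**Grid graphs.** Asano and Doerr [3] find shortest paths in $n\times n$ grids in polynomial time and $O(n^{1+\varepsilon})$ space. For reachability in monotone grids, Chakraborty and Tewari [6] achieve $O(n^\varepsilon)$ space and $n^{O(1/\varepsilon)}$ time by storing a frontier on a few grid lines.

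**Ideas that we reuse.** Divide and conquer along non-crossing shortest paths goes back to [9, 15, 17], and the Monge structure of alignment graphs is used in [2]. Lemma 2.1(b) is a case of Topkis's monotonicity theorem [20]. Path recovery follows Hirschberg [11]. Adding expensive edges to keep all distances finite is a standard device; see, e.g., [10].

## 2 Preliminaries

We write $[i..j]$ for an interval of integers. Logarithms are binary.

### 2.1 Monge chains, walks, and boxes

A matrix $D$ is *Monge* if $D[x,y]+D[x',y']\le D[x,y']+D[x',y]$ for all $x\le x'$ and $y\le y'$. A *Monge chain* is a sequence $D_1,\dots,D_h$ of $w\times w$ Monge matrices with integer entries in $[0..G]$. It has *layers* $0,\dots,h$, each with $w$ *positions*. We set $\Lambda=\lceil\log((h+1)w)\rceil+1$.

A *walk* on layers $[a..b]$ is a sequence of positions $\pi=(\pi_a,\dots,\pi_b)$. Its cost and variation are
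$$\mathsf{cost}(\pi)=\sum_{j=a+1}^bD_j[\pi_{j-1},\pi_j],\qquad \mathsf{var}(\pi)=\sum_{j=a+1}^b|\pi_j-\pi_{j-1}|.$$
We compare walks pointwise and write $\wedge,\vee$ for the pointwise minimum and maximum. Applying the Monge inequality to each term gives
$$\mathsf{cost}(\pi\wedge\rho)+\mathsf{cost}(\pi\vee\rho)\le\mathsf{cost}(\pi)+\mathsf{cost}(\rho).\tag{1}$$

A *box* $R$ on layers $[a..b]$ is a sequence of non-empty intervals of positions $R_a,\dots,R_b$, called *windows*. It contains the walks with $\pi_j\in R_j$ for all $j$. Its *size* is $|R|=\sum_j|R_j|$. We write $R[c..d]$ for its restriction to layers $[c..d]$, and $R\cdot S$ for the concatenation of boxes on adjacent ranges of layers. A box is stored as the list of its *runs*, that is, maximal ranges of layers with equal windows.

Given an initial vector $\varphi:R_a\to\mathbb Z_{\ge0}$, the *price* of $\pi$ is $\varphi(\pi_a)+\mathsf{cost}(\pi)$. A walk in $R$ is *optimal* if it has minimum price. Inequality (1) also holds for prices, so the optimal walks are closed under $\wedge$. Hence there is a pointwise smallest one, the *leftmost optimal walk* $\mathsf{lm}(R,\varphi)$. We omit $\varphi$ when it is clear.

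For $d\in[a..b]$ and $v\in R_d$, let $\gamma^{d,v}$ be the leftmost optimal walk of the box $R[a..d]$ with its last window replaced by $\{v\}$. Let $f_d(v)$ be its price.

**Lemma 2.1.** *Let $\pi=\mathsf{lm}(R,\varphi)$.*

* *(a) If a box $S\subseteq R$ on the same layers contains $\pi$, then $\mathsf{lm}(S)=\pi$.*
* *(b) If $R'$ differs from $R$ only on layer $c$, and $\max R_c<\min R'_c$, then $\pi\le\mathsf{lm}(R')$. Here $\varphi$ is assumed to be defined on both first windows.*
* *(c) For $a\le c\le d\le b$, we have $\pi[a..c]=\gamma^{c,\pi_c}$ and $\pi[c..b]=\mathsf{lm}(R[c..b],f_c)$. Moreover, $\pi[c..d]$ is the leftmost cheapest walk from $\pi_c$ to $\pi_d$ in $R[c..d]$.*

*Proof.* In (a), the optimal walks of $S$ are optimal in $R$ and include $\pi$.

For (b), let $\pi'=\mathsf{lm}(R')$. Then $\pi\wedge\pi'$ lies in $R$ and $\pi\vee\pi'$ lies in $R'$. By (1), both are optimal in their boxes. Hence $\pi\le\pi\wedge\pi'\le\pi'$.

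For (c), replacing $\pi[a..c]$ by another walk in $R[a..c]$ that ends at $\pi_c$ gives a walk in $R$. So $\pi[a..c]$ has minimum price among these walks, and every other minimiser extends to an optimal walk of $R$ and lies weakly to its right. The same argument applies to $\pi[c..d]$. Finally, the optimal walks of $(R[c..b],f_c)$ are exactly the suffixes of the optimal walks of $(R,\varphi)$. ∎

**Fact 2.2 ([1]).** *Given constant-time access to a $p\times q$ Monge matrix, the minimum of every column, and the smallest row attaining it, can be found in $O(p+q)$ time and space.*

### 2.2 Model of computation

We use the word RAM with $\Theta(\log n)$-bit words. The input is read-only and supports constant-time random access. The output is a write-only stream. Space is the number of words of working memory. For a Monge chain, we assume that each entry is computable in constant time and that $w$ and $hG$ fit in $O(1)$ words.

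## 3 Warm-up: Cutting at narrow layers

Fix an integer $W\ge1$ and call a window *narrow* if it has at most $W$ positions. A box is *admissible* if it spans at least two layers and its first window is narrow. An admissible box is *wide* if it has an inner layer (one that is neither first nor last) and none of its inner windows is narrow.

We define two tasks for an admissible box $R$ on layers $[a..b]$ with a stored vector $\varphi$.

* $\mathsf{Solve}(R,\varphi,\mu)$, for a *marked* layer $\mu\in[a..b]$: for each $v\in R_b$ in increasing order, report $f_b(v)$ and the position of $\gamma^{b,v}$ on layer $\mu$.
* $\mathsf{Trace}(R,\varphi)$, for $|R_b|=1$: report the price of $\mathsf{lm}(R)$, and then its positions in order of layers.

Results are passed to the caller one at a time and need not be stored. We first reduce both tasks to $\mathsf{Solve}$ on wide boxes.

**Lemma 3.1.** *Let $C\ge1$ and $\eta\in(0,1]$, and let $R$ be admissible. Suppose that $\mathsf{Solve}$ takes at most $C|S|^{1+\eta}$ time on every wide box $S$ with $|S|\le|R|$. Then, on $R$, $\mathsf{Solve}$ takes $O(C|R|^{1+\eta})$ time and $\mathsf{Trace}$ takes $O(C\Lambda|R|^{1+\eta})$ time.*

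*Apart from one call on a wide box at a time, they store $O(W+\Lambda)$ words and $O(1)$ boxes, each with at most $O(1)$ more runs than $R$.*

*Proof.* **Solve.** Cut $R$ at all narrow inner layers into pieces $R[c..d]$, with consecutive pieces sharing one layer. Each piece is wide or has $d=c+1$.

We process the pieces in order, using $f_c$ as the initial vector of $R[c..d]$. If $d=c+1$, we apply Fact 2.2 to the Monge matrix $f_c(u)+D_d[u,v]$, taking $|R_c|$ columns at a time. This costs $O(|R_c|+|R_d|)$ time and $O(W)$ space. Otherwise, we call the routine for wide boxes.

By Lemma 2.1(c), the leftmost optimal walk of the piece ending at $v$ is $\gamma^{d,v}[c..d]$. If it starts at $u$, then $\gamma^{d,v}[a..c]=\gamma^{c,u}$. So, if $c\le\mu\le d$, we mark layer $\mu$ in the piece. Otherwise, we mark layer $c$ and, when $\mu<c$, look up the position on layer $\mu$ stored for $u$. The results of each piece but the last fit in $O(W)$ words. Each piece has size at most $|R|$, and the sizes sum to at most $2|R|$. The time bound follows.

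**Trace.** Let $\pi=\mathsf{lm}(R)$. One call to $\mathsf{Solve}$ with $\mu=a$ gives its price and $\pi_a$. Suppose that we know $\pi_c$ and $\pi_d$, with $d-c\ge2$. We call $\mathsf{Solve}$ on $R[c..d]$ with the end windows replaced by $\{\pi_c\}$ and $\{\pi_d\}$, the zero initial vector, and $\mu=\lfloor(c+d)/2\rfloor$. By Lemma 2.1(c), this gives $\pi_\mu$. We recurse on $[c..\mu]$, report $\pi_\mu$, and recurse on $[\mu..d]$.

The recursion has at most $\Lambda$ levels, and each frame keeps $O(1)$ words. On each level, the boxes have total size at most $2|R|$. ∎

## 4 Shortest walks in a Monge chain

In this section, we prove the main technical result.

**Theorem 4.1.** *Consider a Monge chain, positions $x$ and $z$, a positive integer $V$, and $\eta\in(0,1]$ with $1/\eta$ an integer. Let $\mathrm{OPT}$ be the minimum cost of a walk from $x$ on layer $0$ to $z$ on layer $h$.*

*There is a deterministic algorithm that uses $O(\Lambda\cdot(hw)^{1+\eta})$ time and $\sqrt V\cdot\Lambda^{O(1/\eta^2)}$ space. It lists the distances from $x$ to the positions of layer $h$, from left to right, and outputs a cheapest walk to $z$.*

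*The algorithm may instead stop and report failure. It does not fail if every walk of cost at most $\mathrm{OPT}+5G\Lambda$, on any range of layers, has variation at most $V$.*

The algorithm runs $\mathsf{Solve}$ on the box with first window $\{x\}$, all other windows full, and $\varphi=0$. It then runs $\mathsf{Trace}$ on the same box with last window $\{z\}$. By Lemma 3.1, it remains to implement $\mathsf{Solve}$ on wide boxes.

We use integer parameters $s,t\ge40$, chosen in Section 4.3, and set
$$B=\lceil\sqrt V\rceil,\qquad W=sB.$$

### 4.1 Storing a walk approximately

The *outline* of a walk $\pi$ on $[a..b]$ is the sequence $g$ defined as follows. We set $g_a=\pi_a$. For $j>a$, we set $g_j=g_{j-1}$ if $|\pi_j-g_{j-1}|\le B$, and $g_j=\pi_j$ otherwise. Thus $|g_j-\pi_j|\le B$ for all $j$.

The walk moves by more than $B$ between consecutive changes of $g$, so $g$ has at most $1+\mathsf{var}(\pi)/B$ runs. We build outlines directly from the output of $\mathsf{Trace}$. If an outline needs more than $1+V/B$ runs, the algorithm reports failure. This is the only way it can fail.

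Suppose that a box $Z$ contains $\pi$. *Cutting $Z$ along $g$* produces a *left part* and a *right part*, with windows
$$Z_j\cap(-\infty,\,g_j+B]\qquad\text{and}\qquad Z_j\cap[g_j-B,\,\infty),$$
respectively. The left part contains every walk $\rho\le\pi$ of $Z$, and the right part contains every walk $\rho\ge\pi$ of $Z$.

The two parts overlap, so their sizes may sum to more than $|Z|$. We therefore measure boxes by their *excess*:
$$\mathsf{ex}(Z)=\sum_j\max\{0,\,|Z_j|-(2B+1)\}.$$

**Observation 4.2.** *On every layer, the excesses of the two parts sum to at most the excess of $Z$.*

*Proof.* The two windows are subsets of $Z_j$ and share at most $2B+1$ positions. If both have positive excess, the bound follows by adding their sizes. Otherwise, it follows from inclusion in $Z_j$. ∎

### 4.2 Algorithm for wide boxes

Fix a wide box $R$ on layers $[a..b]$, an initial vector $\varphi$, and $K=|R|$. The walks $\gamma^{d,v}$ below refer to this box and vector. Every inner window has more than $sB$ positions, so the number of layers $h'=b-a+1\le3(b-a-1)$ satisfies
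$$h'\le\frac{3K}{sB},\qquad\text{and hence}\qquad(2B+1)h'\le\frac{9K}{s}.\tag{2}$$

**Definition 4.3.** A *tube decomposition at layer $c$* is a sequence of boxes $U_1,\dots,U_q\subseteq R[a..c]$ on layers $[a..c]$, called *tubes*, such that:

1. their last windows $I_1,\dots,I_q$ partition $R_c$ from left to right;
2. $U_i$ contains $\gamma^{c,u}$ for every $u\in I_i$;
3. $\mathsf{ex}(U_i)\le K/s$ for every $i$;
4. $q\le3s\Lambda$.

At layer $a$, we obtain a decomposition by dividing $R_a$ into at most $s$ intervals of at most $B$ positions each.

We then proceed in *stages*. A stage turns a decomposition at layer $c$ into one at a later layer $d$. We take $d$ to be the first layer with $\sum_{j=c+1}^d|R_j|>K/t$, or $d=b$ if there is none. There are at most $t$ stages, and in each of them
$$\sum_{c<j<d}|R_j|\le K/t.\tag{3}$$

Once we have a decomposition at layer $b$, we call $\mathsf{Solve}(U_i,\varphi,\mu)$ for $i=1,\dots,q$ and forward the results. They are correct by property 2 and Lemma 2.1(a).

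We now describe one stage, given the tubes $U_1,\dots,U_q$ at layer $c$.

**Probing one target.** A *probe* receives a position $v\in R_d$ and a box $Z\subseteq R[a..d]$ that contains $\gamma^{d,v}$. It returns the outline of $\gamma^{d,v}$ and the exact position of this walk on layer $c$.

Call an index $i$ *relevant* if $I_i$ meets $Z_c$. The relevant indices form an interval. For each of them, define
$$R^i=R[a..c-1]\cdot I_i\cdot Z[c+1..d-1]\cdot\{v\},\qquad\pi^i=\mathsf{lm}(R^i,\varphi),$$
where a factor with no layers is omitted. The boxes $R^i$ are used only in the analysis.

**Claim 4.4.** *The walks $\pi^i$ have the following properties.*

* *(a) $\pi^i\le\pi^{i'}$ for $i<i'$.*
* *(b) If a box $Y\subseteq Z[c+1..d-1]$ contains $\pi^i[c+1..d-1]$, then $\pi^i=\mathsf{lm}(U_i\cdot Y\cdot\{v\})$.*
* *(c) $\gamma^{d,v}=\pi^i$ for the smallest relevant $i$ that minimises the price of $\pi^i$.*

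*Proof.* Part (a) is Lemma 2.1(b).

For (b), Lemma 2.1(c) gives $\pi^i[a..c]=\gamma^{c,u}$ for some $u\in I_i$, so this prefix lies in $U_i$. Hence $U_i\cdot Y\cdot\{v\}$ is a sub-box of $R^i$ containing $\pi^i$, and Lemma 2.1(a) applies.

For (c), let $I_i$ contain the position of $\gamma^{d,v}$ on layer $c$. Then $i$ is relevant and $R^i$ contains $\gamma^{d,v}$, so $\pi^i=\gamma^{d,v}$. Every $\pi^{i'}$ is a walk in $R[a..d]$ ending at $v$, so none has a smaller price. If $i'<i$, then $\pi^{i'}$ lies strictly left of $\gamma^{d,v}$ on layer $c$, so its price is strictly larger. ∎

The probe computes all the walks $\pi^i$ by a binary recursion. A node of the recursion holds an interval of relevant indices and a box $Y$ that contains $\pi^i[c+1..d-1]$ for each of them. The root holds all relevant indices and $Y=Z[c+1..d-1]$. A node does the following.

1. Take the median index $i$ and call $\mathsf{Trace}(U_i\cdot Y\cdot\{v\},\varphi)$. Record the price of $\pi^i$, its outline, and its position on layer $c$.
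2. Cut $Y$ along this outline. Recurse on the smaller indices with the left part and on the larger indices with the right part.

Claim 4.4(a) preserves the invariant, and Claim 4.4(b) shows that step 1 finds $\pi^i$. We keep the best record seen so far, breaking ties towards smaller $i$. By Claim 4.4(c), the final record is the answer.

**Building the new tubes.** The procedure $\mathsf{Split}(Z)$ receives a box $Z\subseteq R[a..d]$ that contains $\gamma^{d,v}$ for all $v\in Z_d$. We start it with $Z=R[a..d]$.

If $\mathsf{ex}(Z)\le K/s$, it outputs $Z$ as a tube. Otherwise, it probes the median $v$ of $Z_d$, obtaining an outline $g$ and a position $u$ on layer $c$. It then performs three steps.

1. Take the left part of $Z$ along $g$. Keep only the positions $\le u$ on layer $c$ and the positions $<v$ on layer $d$. If the last window is non-empty, call $\mathsf{Split}$ on this box.
2. Output the tube with windows $Z_j\cap[g_j-B..g_j+B]$ for $j<d$ and last window $\{v\}$.
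3. Take the right part of $Z$ along $g$. Keep only the positions $\ge u$ on layer $c$ and the positions $>v$ on layer $d$. If the last window is non-empty, call $\mathsf{Split}$ on this box.

**Claim 4.5.** *The procedure outputs a tube decomposition at layer $d$. Its recursion has at most $\Lambda$ levels, with at most $s$ probes on each.*

*Proof.* By Lemma 2.1(b), $\gamma^{d,v'}\le\gamma^{d,v}\le\gamma^{d,v''}$ whenever $v'<v<v''$. So the recursive calls satisfy the precondition, and properties 1 and 2 hold. Property 3 follows from the stopping rule, since the tube of step 2 has excess zero.

The last window halves at each level, so there are at most $\Lambda$ levels. By Observation 4.2, the boxes on one level have total excess at most $K$. Only those with excess above $K/s$ are probed, so there are at most $s$ probes per level. The number of tubes is at most $2s\Lambda+1\le3s\Lambda$. ∎

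### 4.3 Complexity

We first bound the recursive calls made for $R$. For a call $\mathsf{Trace}(U_i\cdot Y\cdot\{v\},\varphi)$, let $\beta=\mathsf{ex}(Y)$. For a final call $\mathsf{Solve}(U_i,\varphi,\mu)$, let $\beta=0$. Set $\alpha=10K/s$.

**Claim 4.6.** *There are at most $7ts\Lambda^2$ calls. Each is made on an admissible box of size at most $\alpha+\beta$. Each $\beta$ is at most $K/t$, and their sum is at most $\Lambda^2K$.*

*Proof.* Every call spans at least two layers and has its first window inside $R_a$, so its box is admissible. Its size is at most $\mathsf{ex}(U_i)+\beta+(2B+1)h'$, which is at most $\alpha+\beta$ by (2).

Fix a stage and a level of $\mathsf{Split}$. If $Z$ precedes $Z'$ on this level, then $\max Z_c\le\min Z'_c$, because the cut on layer $c$ is exact. So consecutive probes on this level share at most one relevant index. Each relevant index causes one call, so the level makes at most $q+s\le4s\Lambda$ calls. Summing over levels and stages, and adding the final calls, gives at most $4ts\Lambda^2+3s\Lambda\le7ts\Lambda^2$.

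By (3) and Observation 4.2, the boxes $Z[c+1..d-1]$ on one level of $\mathsf{Split}$ have total excess at most $K/t$. The recursion inside a probe has at most $\Lambda$ levels, since $q\le w$. On each of them, the boxes $Y$ have total excess at most $\mathsf{ex}(Z[c+1..d-1])$. Thus every $\beta$ is at most $K/t$, and one stage contributes at most $\Lambda^2K/t$ to the sum. ∎

Since $s,t\ge40$, each call has size at most $K/2$. Hence at most $\Lambda$ calls on wide boxes are nested at any moment.

**Time.** We show by induction on $K$ that a wide box takes at most $CK^{1+\eta}$ time, for an absolute constant $C\ge1$.

Choosing the stages, forming the first decomposition, and forwarding the results take $O(K)$ time. Every other operation outside the calls is a cut, a copy, an excess computation, or a binary search among the tubes. There are $O(ts\Lambda^2)$ of these. Each takes $O(h'+\Lambda)=O(\Lambda\alpha)$ time, since $1\le h'\le\alpha$.

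By Lemma 3.1 and the inductive hypothesis, a call takes $O(C\Lambda(\alpha+\beta)^{1+\eta})$ time. Note that $(\alpha+\beta)^{1+\eta}\le2\alpha^{1+\eta}+2\beta^{1+\eta}$. By Claim 4.6, there is a constant $c_0\ge1$, independent of $C,s,t,\eta$, such that the total time is at most
$$c_0K+c_0C\Lambda\Big(7ts\Lambda^2\alpha^{1+\eta}+\Lambda^2K\,(K/t)^\eta\Big)\le c_0K+c_0C\Lambda^3\Big(\frac{700\,t}{s^\eta}+\frac1{t^\eta}\Big)K^{1+\eta}.$$
We choose
$$L=\lceil1402\,c_0\Lambda^3\rceil,\qquad t=L^{1/\eta},\qquad s=(tL)^{1/\eta},\qquad C=2c_0.$$
Then $700t/s^\eta+1/t^\eta=701/L$, so each of the two terms on the right is at most $\frac12CK^{1+\eta}$. This completes the induction. Note that $t\le s=\Lambda^{O(1/\eta^2)}$.

**Space.** Every stored outline has $O(\sqrt V)$ runs. A cut adds $O(\sqrt V)$ runs to a box, and changing one window adds at most two. Every box formed while processing $R$ is built from $R$ by $O(\Lambda)$ such operations and at most two concatenations. It therefore has at most $O(\Lambda\sqrt V)$ more runs than $R$. As the nesting depth is at most $\Lambda$, every box has $O(\Lambda^2\sqrt V)$ runs.

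Each nesting level stores:

* two tube decompositions, which amount to $O(s\Lambda)$ boxes;
* two recursion stacks of depth at most $\Lambda$, with $O(1)$ boxes and outlines per frame;
* the $O(W+\Lambda)$ words and $O(1)$ boxes of Lemma 3.1.

Over all nesting levels, this is $O(s\Lambda^4\sqrt V)$ words.

**Absence of failure.** Let $\mathsf{base}(S)$ be the minimum cost of a walk in a box $S$, ignoring the initial vector. Restricting $S$ to fewer layers does not increase this value.

**Claim 4.7.** *Every walk outlined while processing $R$, outside the recursive calls, has cost at most $\mathsf{base}(R)+5G$. Every wide box $S$ on the next nesting level has $\mathsf{base}(S)\le\mathsf{base}(R)+5G$.*

*Proof.* Moving one position of a walk increases its cost by at most $2G$, and by at most $G$ if the position is first or last.

For any box $S$ and any initial vector, $\mathsf{cost}(\mathsf{lm}(S))\le\mathsf{base}(S)+G$. Indeed, take a cheapest walk in $S$ and move its first position to that of $\mathsf{lm}(S)$. The two walks now pay the same initial value, and $\mathsf{lm}(S)$ is optimal.

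Pinning the last window adds at most $G$ to the base, so $\mathsf{cost}(\gamma^{d,v})\le\mathsf{base}(R)+2G$. Moving the position of $\gamma^{d,v}$ on layer $c$ into $I_i$ gives a walk in $R^i$. Therefore $\mathsf{base}(R^i)\le\mathsf{base}(R)+4G$, and $\mathsf{cost}(\pi^i)\le\mathsf{base}(R)+5G$. The outlined walks are exactly the walks $\pi^i$.

Finally, by the construction in Lemma 3.1, every wide box on the next level contains the restriction to its layers of some $\pi^i$ or some $\gamma^{b,v}$. ∎

The wide boxes on the first nesting level contain a restriction of an optimal walk to $z$, so their base is at most $\mathrm{OPT}$. By Claim 4.7, every outlined walk has cost at most $\mathrm{OPT}+5G\Lambda$. Under the condition of Theorem 4.1, its outline has at most $1+V/B$ runs, and the algorithm does not fail.

**Summary.** The initial boxes have size at most $hw+1$. By Lemma 3.1, the algorithm takes $O(\Lambda\cdot(hw)^{1+\eta})$ time. It uses $O(s\Lambda^4\sqrt V)=\sqrt V\cdot\Lambda^{O(1/\eta^2)}$ space. Both bounds hold whether or not it fails. This proves Theorem 4.1. ∎

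## 5 Edit distance and language edit distance problems

### 5.1 From grids to Monge chains

We arrange the grid by antidiagonals. Consider vertices $(\ell,x)$, where $\ell\in[0..h]$ and $x$ ranges over $w$ consecutive integers. If $\ell\equiv x\pmod2$, the vertex represents the *grid point* $\big(\frac{\ell-x}2,\frac{\ell+x}2\big)$. Otherwise, it is the *midpoint* of a diagonal edge.

Every vertex with $\ell<h$ has a *straight* edge to $(\ell+1,x)$, which has weight zero if the vertex is a midpoint. A grid point may also have *slanted* edges to $(\ell+1,x\pm1)$. Suppose that all weights lie in $[0..M]$, and define
$$D_\ell[x,z]=\min_y\big\{M|x-y|+\mathsf{weight}\big((\ell-1,y)\to(\ell,z)\big)\big\},$$
where $y$ ranges over the at most three edges entering $(\ell,z)$. A walk in this chain is a path that may also *jump* within a layer, paying $M$ per unit of distance.

**Lemma 5.1.** *Each $D_\ell$ is Monge, its entries are computable in constant time, and $M(|x-z|-1)\le D_\ell[x,z]\le Mw$.*

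*Proof.* The lower bound holds because $|y-z|\le1$. The upper bound follows by using the straight edge.

For the Monge property, take $x\le x'$ and $z<z'$. Let $D_\ell[x,z']$ be attained by an edge $y\to z'$, and $D_\ell[x',z]$ by an edge $y'\to z$. If $y<y'$, then $z'\le y+1\le y'\le z+1\le z'$, so the two edges are $y\to y+1$ and $y+1\to y$. This is impossible, because one of two adjacent vertices is a midpoint.

Hence $y'\le y$, and so $|x-y'|+|x'-y|\le|x-y|+|x'-y'|$. Using the edge $y'\to z$ for $D_\ell[x,z]$ and the edge $y\to z'$ for $D_\ell[x',z']$ gives the Monge inequality. ∎

**Proof of Theorem 1.3.** We may assume $m+m'\ge1$ and $U\ge1$. Take $h=m+m'$, positions $x\in[-m..m']$, and $M=hU+1$. The horizontal and vertical edges of the input become slanted edges. The weight of each diagonal edge is placed on the straight edge leaving its tail. All other straight edges have weight zero, and there are no other slanted edges.

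A path from $(0,0)$ without jumps follows the input grid and, if it leaves the rectangle, continues straight at no cost. All grid distances are below $M$, so no cheapest walk jumps. Hence the distance to position $x$ of layer $h$ is the grid distance to the last point of the rectangle on diagonal $x$. The positions $-m,\dots,m'-m$ give the required row, and we take $z=m'-m$.

We have $G=Mw$ and $\mathrm{OPT}<M$. By Lemma 5.1, every walk satisfies $\mathsf{var}\le h+\mathsf{cost}/M$. So the condition of Theorem 4.1 holds with $V=h+1+5w\Lambda=O(n\log n)$.

A constant $\eta\le\varepsilon/3$ gives the first pair of bounds. For the second, take $1/\eta=\lceil(\Lambda/\log\Lambda)^{1/3}\rceil$. Then both $(hw)^\eta$ and $\Lambda^{O(1/\eta^2)}$ are $2^{O((\log n)^{2/3}(\log\log n)^{1/3})}=n^{o(1)}$. ∎

**Proof of Theorem 1.4.** If the lengths differ by more than $k$, we report $k+1$. Otherwise, take $h=|X|+|Y|$, positions $x\in[-k..k]$, $z=|Y|-|X|$, and $M=2$. Extend both strings in both directions with a new character.

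Every grid point has all slanted edges that stay within the positions, each of weight 1. The straight edge leaving $(i,j)$ has weight 1 if $X[i+1]\ne Y[j+1]$, and 0 otherwise. An alignment of cost at most $k$ stays within $[-k..k]$. Hence $\mathrm{OPT}\le\mathsf{ed}(X,Y)$ whenever $\mathsf{ed}(X,Y)\le k$.

We next show that jumps never help. Let $E(i,j)=\mathsf{ed}(X[1..i],Y[1..j])$ for $i,j\ge0$, and $E(i,j)=|i-j|$ otherwise. The two formulas agree on the axes. Hence $E$ changes by at most 1 along every horizontal or vertical edge, and $E(i+1,j+1)$ is at most $E(i,j)$ plus the weight of the diagonal edge.

Give each grid point the potential $E$, and give the midpoint between $(i,j)$ and $(i+1,j+1)$ the potential $E(i+1,j+1)$. No edge raises the potential by more than its weight. The neighbours of this midpoint in its layer are $(i+1,j)$ and $(i,j+1)$, so a unit jump raises the potential by at most 1 while costing 2. Every walk from the source to $z$ therefore costs at least $\mathsf{ed}(X,Y)$ plus the total length of its jumps.

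Thus $\mathrm{OPT}\ge\mathsf{ed}(X,Y)$. If $\mathsf{ed}(X,Y)\le k$, then equality holds and a cheapest walk is an optimal alignment.

In this chain, $D_\ell[x,x']\ge|x-x'|$, so every walk has $\mathsf{var}\le\mathsf{cost}$. We apply Theorem 4.1 with $G=2w$, $V=k+5G\Lambda=O(k\log n)$, and a constant $\eta\le\varepsilon/3$. If $\mathsf{ed}(X,Y)\le k$, the algorithm does not fail. If it fails or finds $\mathrm{OPT}>k$, we report $k+1$. The time is $O(\Lambda(nk)^{1+\eta})=O(n^{1+\varepsilon}k)$, and the space is $\tilde O(\sqrt k)$. ∎

### 5.2 Sequence comparison

**Corollary 5.2.** *For sequences of length at most $n$, the weighted edit distance, a longest common subsequence, the dynamic time warping distance, and the discrete Fréchet distance can be computed in $O(n^{2+\varepsilon})$ time and $\tilde O(\sqrt n)$ space. Here costs and point distances are integers in $[0..n^{O(1)}]$, computable in constant time.*

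*Proof.* Weighted edit distance is an instance of Grid-SP. For a longest common subsequence, charge 1 for insertions and deletions and 2 for substitutions. For dynamic time warping, weight each edge by the distance between the pair of points at its head. For the Fréchet distance, binary search for the threshold, giving weight 1 to edges that enter a pair above the threshold and weight 0 to the others. In the last two cases, the initial pair is accounted for separately. ∎

The next problem is solved by Sellers's algorithm [19] in $O(nm)$ time and $O(m)$ space.

**Corollary 5.3.** *Given a pattern $P$ of length $m$ and a text $T$ of length $n\ge m$, the values $\min_i\mathsf{ed}(P,T[i+1..j])$ for all $j$ can be listed in $O(nm^{1+\varepsilon})$ time and $\tilde O(\sqrt m)$ space.*

*Proof.* Each value is at most $m$, so it is attained by a substring of length at most $2m$. For each block of $m$ consecutive values of $j$, apply Theorem 1.3 to $P$ and the at most $3m$ relevant characters of $T$, with zero weights on the first row. ∎

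### 5.3 Palindromes and squares

We use two identities from [5, Appendix A]. For every string $S$,
$$\mathsf{ed}(S,\mathrm{PAL})=\min_{S=AcA',\ |c|\le1}\mathsf{ed}(A^R,A')=\tfrac12\,\mathsf{ed}(S,S^R),\qquad\mathsf{ed}(S,\mathrm{SQ})=\min_{S=AA'}\mathsf{ed}(A,A').\tag{4}$$

**Corollary 5.4.** *Given a string $T$ of length $n$, the edit distances from all prefixes of $T$ to PAL can be listed in $O(n^{2+\varepsilon})$ total time and $\tilde O(\sqrt n)$ space.*

*Proof.* Take the alignment grid of $T^R$ and $T$. The point $(i,j)$ represents the substring $T[n+1-i..j]$, which has length $i+j-n$ when this number is non-negative. Give weight zero to every edge that enters a point with $i+j\le n+1$, and keep the unit costs elsewhere.

Consider a path to $(n,j)$. Its last point with coordinate sum at most $n+1$ represents a centre $c$ of length 0 or 1. The rest of the path is an alignment of $A^R$ with $A'$, where $T[1..j]=AcA'$. Conversely, every such alignment gives a path of no greater weight. By (4), the distance to $(n,j)$ is $\mathsf{ed}(T[1..j],\mathrm{PAL})$. Theorem 1.3 lists these values. ∎

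**Corollary 5.5.** *Given a string $T$ of length $n$ and a threshold $k\in[1..n]$, the value $\min\{k+1,\mathsf{ed}(T,\mathrm{PAL})\}$ can be computed in $O(n^{1+\varepsilon}k)$ time, and $\min\{k+1,\mathsf{ed}(T,\mathrm{SQ})\}$ in $O(n^{1+\varepsilon}k^2)$ time. Both algorithms are deterministic and use $\tilde O(\sqrt k)$ space.*

*Proof.* By (4), for palindromes it suffices to apply Theorem 1.4 to $T$ and $T^R$ with threshold $\min\{2k,n\}$. For squares, we apply it in turn to the at most $k+1$ splits $T=AA'$ in which the two lengths differ by at most $k$. ∎
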